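\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Hp}{\mathcal{H}^+}
\newcommand{\Ip}{\mathcal{I}^+}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The extremal threshold for charged massless Vlasov fields]{The extremal black hole threshold for charged massless Vlasov fields in spherical symmetry}
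\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spherically symmetric Einstein--Maxwell--massless Vlasov system when the electric repulsion of the particles dominates their angular momentum. For an explicit open class of large characteristic data, we prove that every black hole converges to a Reissner--Nordstr\"om solution, and that the black holes at the threshold of collapse are extremal. Near extremal Reissner--Nordstr\"om, this threshold is a Lipschitz hypersurface. This proves, in this regime, the codimension-one stability conjecture of Kehle and Unger.

When matter is present on the critical orbits, the Ricci curvature of the threshold solutions grows linearly along the event horizon. We also construct an open set of data with a regular centre in which a hypersurface of extremal black holes separates dispersion from the formation of subextremal black holes.
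\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the late-time behaviour of self-gravitating collisionless systems of massless particles of charge $\ee>0$. Such a system consists of a spacetime $(\mathcal M,g)$, a closed two-form $\mathbf F$, and a distribution function $f\geq0$ on the null-shell $\mathcal P\subset T^*\mathcal M$. They solve the \emph{Einstein--Maxwell--massless Vlasov system}
\begin{equation}\tag{EMV}\label{EMV}
\Ric(g)-\tfrac12\mathrm R(g)g=8\pi\big(\mathrm T^{\mathrm{EM}}+\mathrm T[f]\big),\qquad \nabla^\nu\mathbf F_{\mu\nu}=4\pi\ee\,\mathrm N[f]_\mu,\qquad \mathbb X_{g,\mathbf F}(f)=0.
\end{equation}
Here $\mathbb X_{g,\mathbf F}$ generates the Lorentz force flow, $4\pi\mathrm T^{\mathrm{EM}}_{\mu\nu}=\mathbf F_{\mu\alpha}\mathbf F_\nu{}^\alpha-\frac14g_{\mu\nu}\mathbf F_{\alpha\beta}\mathbf F^{\alpha\beta}$, and
$$\mathrm N[f]_\mu=\int_{\mathcal P_x}fp_\mu\,\dr\mu_{\mathcal P_x},\qquad\qquad \mathrm T[f]_{\mu\nu}=\int_{\mathcal P_x}fp_\mu p_\nu\,\dr\mu_{\mathcal P_x}.$$

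With the nonlinear stability of black holes in view, Bigorgne and Velozo Ruiz \cite{BV} proved decay estimates for massless Vlasov fields and their derivatives on Schwarzschild. Their method exploits the redshift effect and the instability of the trapped orbits. Consider now a Reissner--Nordstr\"om black hole of mass $M$ and charge $Q$, and particles of angular momentum $L<\ee Q$. As $Q\to M$, the redshift disappears and the trapped orbits merge with the event horizon, so both mechanisms fail at the same place. We solve the nonlinear problem in spherical symmetry, uniformly through this limit and beyond it.

\subsection{State of the art on massless Vlasov fields and extremal black holes}

\subsubsection{Massless Vlasov fields on black hole exteriors}
Linear decay estimates were obtained by Andersson--Blue--Joudioux \cite{ABJ} on very slowly rotating Kerr, and in \cite{B,BV} on Schwarzschild. Velozo Ruiz \cite{V} proved the nonlinear stability of Schwarzschild in spherical symmetry, using Jacobi fields to control the distribution function. Weissenbacher \cite{W} treated neutral particles on a fixed Reissner--Nordstr\"om background. In the extremal case he found polynomial decay, and non-decay of transversal derivatives of $\mathrm T[f]$ along the horizon. This is a kinetic version of the Aretakis instability \cite{A}.

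\subsubsection{The extremal threshold}
Kehle and Unger \cite{KU} constructed one-parameter families of solutions to \eqref{EMV} which pass from dispersion to collapse through an extremal black hole. The exterior of their critical solution is exactly Reissner--Nordstr\"om at late advanced times. They made two conjectures which we address here.
\begin{itemize}
\item Extremal Reissner--Nordstr\"om is asymptotically stable in codimension one for the spherically symmetric system \eqref{EMV}, with possible growth transversally to the horizon \cite[Conjecture 1]{KU}.
\item Extremal critical collapse is stable: near their critical solution, a hypersurface of asymptotically extremal black holes separates dispersion from collapse.
\end{itemize}
For a small \emph{neutral} scalar field, Angelopoulos--Kehle--Unger \cite{AKU1,AKU2} proved the analogue of the first conjecture. They also showed that the extremal solutions form a $C^1$ threshold, with critical exponent $\frac12$, as had been suggested by the numerical work \cite{MRT}. The charge is not dynamical in that model, and a regular centre is impossible.

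Charged matter produces stronger instabilities. For the charged scalar field, Gajic \cite{G} proved growth of the transversal energy density on a fixed background, and Gelles--Pretorius \cite{GP} studied the nonlinear problem numerically. See \cite{E} for numerical work on the threshold with charged Vlasov matter.

\subsection{The main results}

We write $X\lesssim Y$ if $X\leq CY$, and $X\sim Y$ if also $Y\lesssim X$. The dependence of the constants is specified at the start of Section \ref{Sec3}.

\subsubsection{The coordinate system}
We write a spherically symmetric metric as
\begin{equation}\label{metric}
g=r^2\big(h+g_{\mathbb S^2}\big),\qquad h=-G(U,s)\,\dr U^2-2\,\dr U\dr s,\qquad w\coloneqq\frac1r .
\end{equation}
The level sets of $U$ are outgoing null cones, and $s\geq0$ is an affine parameter for $h$ along them. We impose $G=\partial_sG=0$ on the ingoing cone $\{s=0\}$. The charge $Q$ and the renormalised Hawking mass $\varpi$ are defined by
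$$\mathbf F=Q\,\mathrm{vol}_h,\qquad\qquad h^{-1}(\dr w,\dr w)=F\coloneqq w^2-2\varpi w^3+Q^2w^4 .$$
Up to rotations, a particle is determined by $(U,s)$, its angular momentum $L>0$, and the number $y>0$ given by $r^2p^U=Ly$.

\subsubsection{The initial data}
Fix $0<U_0<U_0'<U_1$ and a compact set $\K=[U_0',U_1]\times[y_0,y_1]\times[L_0,L_1]$ with $y_0,L_0>0$. A \emph{datum} is a triple $(M,Q_0,f_0)$, where $f_0(U,y,L)\geq0$ is smooth for $U\in[U_0,U_1]$ and supported in $\K$. Data carry the $C^\infty$ topology. We impose the following.
\begin{itemize}
\item The outgoing cone $\{U=U_0\}$ contains no particles. It has mass $M$ and charge $Q_0$, and $F>0$ for $0<w\leq U_0$.
\item On the ingoing cone $\{s=0\}$ we have $f=f_0$, with $w=U_0$ and $\partial_Uw=1$ at $U=U_0$.
\end{itemize}
The constraint equations \eqref{Em} then determine $w$, $Q$ and $\varpi$ on $\{s=0\}$. We assume that they can be solved up to $U_1$, and we set
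$$w_1\coloneqq w(U_1,0),\quad Q_1\coloneqq Q(U_1,0),\quad \varpi_1\coloneqq\min_U\varpi(U,0),\quad P_0\coloneqq8\pi^2\iint\sup_Uf_0(U,y,L)\,L^3\,\dr L\frac{\dr y}y .$$

\begin{definition}
The datum is \emph{admissible} if $Q_1>0$ and
\begin{equation}\tag{H}\label{H}
\cc\coloneqq\max_{0\leq w\leq w_1}\big(1-6\varpi_1w+6Q_0^2w^2\big)+3w_1^2P_0<\sigma_0^2,\qquad\qquad\sigma_0\coloneqq\frac{\ee Q_1}{L_1}.
\end{equation}
\end{definition}

\begin{remark}
This condition is open, and it does not require the mass or the charge of the matter to be small. Indeed, replace $(\ee,f_0)$ by $(\lambda\ee,f_0/\lambda)$ and let $\lambda\to\infty$. The charge profile $Q(U,0)$ is unchanged and $\cc$ stays bounded, while $\sigma_0\to\infty$. At fixed $\ee$, small angular momenta have the same effect (see Section \ref{Sec8}).
\end{remark}

\subsubsection{Statement of the main results}
We denote by $u$ the Bondi time, with $u=1$ on $\{U=U_0\}$.

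\begin{theorem}[The final state for large data]\label{T1}
For an admissible datum, one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item \emph{Noncollapse.} Every outgoing cone with $U\leq U_1$ reaches future null infinity $\Ip$.
\item \emph{Collapse.} There is $U_h\in(U_0,U_1]$ such that $\Hp=\{U=U_h\}$ is a smooth, future complete event horizon, and $u\to\infty$ as $U\uparrow U_h$. There are $M_\infty\geq Q_\infty>0$ and $\theta>0$ such that
\begin{equation}\label{conv}
|\varpi-M_\infty|+|Q-Q_\infty|\lesssim\|f_0\|_\infty\big((1+s)^{-\theta}+(U_h-U)^\theta\big)\qquad\text{for }U\leq U_h .
\end{equation}
If $M_\infty=Q_\infty$, one can take $\theta=1$. Along $\Hp$, $r$ tends to $r_+=M_\infty+(M_\infty^2-Q_\infty^2)^{1/2}$. The coefficients of $g$ in Bondi coordinates converge to those of Reissner--Nordstr\"om as $u\to\infty$, uniformly on $\{r\geq r_++\eta\}$ for every $\eta>0$.
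\end{enumerate}
The noncollapsing data form an open set. Every datum on its boundary with $U_h<U_1$ forms an extremal black hole, that is $M_\infty=Q_\infty$.
\end{theorem}

The condition $U_h<U_1$ only excludes a horizon that enters the domain through its last cone. Near extremality we describe the threshold completely. By scaling, we may take the reference mass equal to $1$.

\begin{theorem}[Codimension-one stability of extremal Reissner--Nordstr\"om]\label{T2}
Let $U_0<1<U_1$ and assume $L_1^2(1-6U_1+6U_1^2)<\ee^2$. There are $\eta_0,\eps_0>0$ and a function $M_*(Q_0,f_0)$, defined for $|Q_0-1|\leq\eta_0$ and $\eps\coloneqq\|f_0\|_\infty\leq\eps_0$, with the following properties. It is Lipschitz for the sup norm, and $|M_*-Q_0|\lesssim\eps$. If $|M-Q_0|\leq\eta_0$, the datum is admissible, $|\varpi-M|+|Q-Q_0|\lesssim\eps$ in the exterior, and:
\begin{enumerate}[label=(\alph*)]
\item If $M<M_*$, the datum is noncollapsing.
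\item If $M=M_*$, an extremal black hole forms. We have
\begin{alignat*}{2}
|\varpi-M_\infty|+|Q-Q_\infty|&\lesssim\eps\big((1+s)^{-1}+u^{-1}\big)\qquad&&\text{in the exterior},\\
|r-M_\infty|+(1+s)^2\,\Ric(\partial_s,\partial_s)&\lesssim\eps(1+s)^{-1}&&\text{on }\Hp.
\end{alignat*}
The maximal development contains no trapped sphere, and it extends smoothly across a Cauchy horizon.
\item If $M>M_*$, a subextremal black hole forms, with final surface gravity $\kappa\sim(M-M_*)^{1/2}$.
\end{enumerate}
\end{theorem}

For any $L_1<\ee$, the assumption holds once $U_1$ is close enough to $1$. Theorem \ref{T2} thus proves \cite[Conjecture 1]{KU} for compactly supported perturbations with $0<L<\ee M$. The support may meet the horizon and the critical orbits, which are the orbits separating escape from capture.

To state the instability, let $e_-\coloneqq\partial_U-\frac G2\partial_s$. This ingoing null vector is parallel for $g$ along the generators of $\Hp$, whose affine parameter is comparable to $s$. Let $Y$ be the multiple of $e_-$ with $Y(r)=-1$.

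\begin{theorem}[Curvature growth along the horizon]\label{T3}
Consider an admissible datum which forms an extremal black hole. Then $\Ric(e_-,e_-)\lesssim1+s$ on $\Hp$. Assume that $f_0>0$ on a segment $\{U\}\times[y_a,y_b]\times\{L\}$ with $U<U_h$, that the orbit issued from $y_a$ reaches $\Ip$, and that the orbit issued from $y_b$ reaches $\Hp$. Then there is $c>0$ such that
$$\Ric(e_-,e_-)\geq cs,\qquad\qquad\Ric(Y,Y)\geq cs\qquad\text{on $\Hp$, for large $s$}.$$
In Theorem \ref{T2}(b), this assumption holds for $Q_0=1$, $f_0=\lambda f_1$ and small $\lambda>0$, provided that $f_1$ is positive at one point of the surface
\begin{equation}\label{yc}
y=y_c(U,L)\coloneqq\frac{1-U}{2}\bigg(\frac\ee L+\sqrt{\frac{\ee^2}{L^2}-U^2}\bigg),\qquad U<1.
\end{equation}
\end{theorem}

By continuous dependence, the solutions with $M$ slightly below $M_*$ then have arbitrarily large $\Ric(e_-,e_-)$ at points visible from $\Ip$. The growth comes from the blueshift of the critical orbits, which is known for test particles \cite{BSW,Z}. Theorem \ref{T3} shows that backreaction does not suppress it.

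Finally, let the ingoing cone extend to $U=\infty$, with $\varpi=Q=0$ beyond the support of $f_0$. It then ends at a regular centre, and $(M,Q_0)$ are determined by $f_0$.

\begin{theorem}[Stable extremal critical collapse]\label{T4}
For every $\ee>0$, there are a compact set $\K_*\subset(0,\infty)^3$, a smooth $f_*\geq0$ supported in $\K_*$, a neighbourhood $\mathcal U$ of $f_*$ among such functions, and $\lambda_0>0$, with the following property. For every $\tilde f\in\mathcal U$ there is $\lambda_*(\tilde f)\in(1-\lambda_0,1+\lambda_0)$ such that, for $|\lambda-1|<\lambda_0$, the datum $f_0=\lambda\tilde f$ with a regular centre
\begin{enumerate}[label=(\alph*)]
\item disperses if $\lambda<\lambda_*$: every outgoing cone reaches $\Ip$, and the solution is flat after a finite retarded time;
\item forms an extremal black hole if $\lambda=\lambda_*$;
\item forms a subextremal black hole if $\lambda>\lambda_*$.
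\end{enumerate}
The function $\lambda_*$ is Lipschitz for the sup norm. There are $\tilde f$ arbitrarily close to $f_*$ for which the critical solution has the curvature growth of Theorem \ref{T3}, and for which the initial cones contain no trapped or marginally trapped sphere when $\lambda$ is near $\lambda_*$.
\end{theorem}

To the best of our knowledge, these are the first nonlinear stability results for extremal black holes with Vlasov matter.

\begin{remark}[Limits of the results]
We do not treat angular momenta $L\geq\ee M$, for which the trapped orbits may stay away from the horizon, nor supports reaching $L=0$. Hence \cite[Conjecture 1]{KU} is proved only in the range stated above. Theorem \ref{T4} establishes the stability of extremal critical collapse for characteristic data near our datum $f_*$, not for the particular Cauchy data of \cite{KU}. Nothing is claimed outside spherical symmetry.
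\end{remark}

\subsection{Difficulties of the problem}
\begin{enumerate}[label=(\alph*)]
\item \emph{The problem is critical.} At the threshold, the charge remaining in the exterior at time $u$ is of order $1/u$. This is also the width of the near-horizon region where it sits. In Bondi coordinates, the matter is therefore a scale-invariant perturbation of the geometry, and the decay rates must be obtained without any loss.
\item \emph{The final state is not known in advance.} The estimates must hold simultaneously for subextremal, extremal and noncollapsing solutions.
\item \emph{Nearby orbits separate.} To show that the threshold is a hypersurface, we must differentiate the solution with respect to the data, uniformly in time.
\end{enumerate}

\subsection{Ideas and strategy of the proof}

\subsubsection{Step 0: The near-horizon model}
For the conformal metric $h$, a particle follows a unit timelike curve with acceleration $\sigma=\ee Q/L$. Near an extremal horizon $G\approx s^2$, so $h$ is close to $\mathrm{AdS}_2$. In this model, the weight $\xi\coloneqq sy$ and the Jacobi fields satisfy
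$$\dot\xi=\tfrac12(1+\xi^2)-\sigma\xi,\qquad\qquad\ddot J=\nu^2J,\qquad\qquad\nu\coloneqq\sqrt{\sigma^2-1}.$$
When $\sigma>1$, $\xi$ converges to $\xi_*=\sigma-\nu$, and both $s$ and $J$ grow like $e^{\nu\tau}$. The function $\xi-\xi_*$ plays the role of the weight $\varphi_-$ of \cite{BV}. The $\mathrm{AdS}_2$ description of the extremal threshold is familiar in physics, see for instance \cite{P}.

\subsubsection{Step 1: Absence of conjugate points}
Under \eqref{H}, the Jacobi equation has a positive potential in the whole exterior. This bounds the momentum support at each point in terms of the data, which in turn preserves the positivity. No smallness is used.

\subsubsection{Step 2: The redshift function}
The late-time geometry is encoded in $A(U)=\dr U/\dr u$, which is a regular function on a bounded interval. The event horizon is its first zero, and the final surface gravity is $-A'(U_h)$. Extremality thus means a double zero. The coordinates \eqref{metric} are fixed by the data, so no modulation of the final parameters is needed.

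\subsubsection{Step 3: Sharp decay}
The deviation from the model of Step 0 is controlled by $A$ and $A'$. This gives the decay rate $(1+s)^{-1+C|A'|}$ for the particle density. At the threshold $A'$ is bounded by a power of $A$, and the loss disappears.

\subsubsection{Step 4: Variation of the data}
The same Jacobi estimates show that $A$ decreases strictly with $M$, which locates the threshold.

\subsection{Structure of the article}
\begin{itemize}
\item \textbf{Section \ref{Sec2}.} We write the reduced system.
\item \textbf{Section \ref{Sec3}.} We prove boundedness and a first decay estimate for large data.
\item \textbf{Section \ref{Sec4}.} We study the redshift function and obtain sharp decay.
\item \textbf{Sections \ref{Sec5}--\ref{Sec8}.} We prove Theorems \ref{T1}--\ref{T4}, in this order.
\item \textbf{Appendix \ref{App}.} We give the local theory of the reduced system.
\end{itemize}

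\section{Preliminaries}\label{Sec2}

\subsection{The conformal reduction}
The trajectories of charged massless particles are conformally invariant. The part of the momentum covector tangent to the quotient is $Lv$, where $v$ is unit timelike for $h$. We identify vectors and covectors using $h$. If $v^\perp$ is the outward unit normal to $v$, the Lorentz force law reads
$$\nabla_vv=\sigma v^\perp,\qquad\qquad\sigma\coloneqq\ee Q/L .$$
Let $\chi$ be the rapidity of $v$. After integration in the angular direction, $\dr\mu_{\mathcal P_x}=2\pi w^2L\,\dr L\,\dr\chi$. We set
$$\av\varphi\coloneqq8\pi^2\iint\varphi f\,L^2\,\dr L\,\dr\chi,\qquad\qquad n\coloneqq\av1 .$$
On the quotient, $4\pi\mathrm N[f]=w^2\av v$ and $4\pi\mathrm T[f]=w^2\av{Lv\otimes v}$. For $\hat g=h+g_{\mathbb S^2}$ we have
$$\Ric(g)=\Ric(\hat g)+2w^{-1}\nabla^2w+\big(w^{-1}\Box w-3w^{-2}|\nabla w|^2\big)\hat g .$$
Consequently, the field equations are equivalent to
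\begin{equation}\label{cov}
\begin{aligned}
\nabla^2w&=\tfrac12F_w\,h+w^3\av{Lv^\perp\otimes v^\perp},&\qquad\mathrm R(h)&=-F_{ww}-6w^2\av L,\\
\dr Q&=\ee\av{v^\perp},&\dr\varpi&=\av{Ev^\perp},
\end{aligned}
\end{equation}
where $E\coloneqq\ee Qw-Lv^\perp(w)$ is the particle energy. The symbols $F_w$ and $F_{ww}$ denote derivatives of the polynomial $F$ at fixed $(\varpi,Q)$. For every $c>0$, the system is invariant under $(r,Q,\varpi,L,f)\mapsto(cr,cQ,c\varpi,cL,c^{-2}f)$, with $h$ and $\ee$ fixed.

\subsection{The reduced system}
The null frame $e_+=\partial_s$, $e_-=\partial_U-\frac G2\partial_s$ satisfies
$$h(e_+,e_-)=-1,\qquad\nabla_{e_+}e_\pm=0,\qquad\nabla_{e_-}e_\pm=\pm\tfrac12G_se_\pm,\qquad\mathrm R(h)=-G_{ss}.$$
We have $v=ye_-+\frac1{2y}e_+$, $v^\perp=-ye_-+\frac1{2y}e_+$ and $\chi=\log y$. With $a\coloneqq-e_+w$ and $b\coloneqq e_-w$, we obtain
$$F=2ab,\qquad\qquad E=\ee Qw+L\Big(yb+\frac a{2y}\Big).$$
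The equations \eqref{cov} split into the outgoing equations
\begin{equation}\label{Ep}
\begin{gathered}
w_s=-a,\qquad a_s=-w^3\av{Ly^2},\qquad b_s=-\tfrac12F_w-\tfrac12w^3\av L,\\
Q_s=\ee\av y,\qquad\varpi_s=\av{Ey},\qquad G_{ss}=F_{ww}+6w^2\av L,
\end{gathered}
\end{equation}
and the ingoing equations
\begin{equation}\label{Em}
\begin{gathered}
e_-w=b,\qquad e_-b=-\tfrac12G_sb+\tfrac14w^3\av{Ly^{-2}},\qquad e_-a=\tfrac12G_sa+\tfrac12F_w+\tfrac12w^3\av L,\\
e_-Q=-\tfrac12\ee\av{y^{-1}},\qquad e_-\varpi=-\tfrac12\av{Ey^{-1}}.
\end{gathered}
\end{equation}
On $\{s=0\}$, the equations \eqref{Em} are ordinary differential equations in $U$. When $f=0$, we find $w(U,0)=U$ and $a=\frac12F|_{w=U}$.

A dot denotes the derivative along an orbit with respect to the proper time $\tau$ of $h$. The Vlasov equation states that $f$ is constant along the solutions of
\begin{equation}\label{flow}
\dot U=y,\qquad\dot s=\frac{1-Gy^2}{2y},\qquad\dot y=y\big(\tfrac12G_sy-\sigma\big),\qquad\dot L=0 .
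\end{equation}
With $U$ as time, this flow preserves $\dr s\,\dr y$. The particle number on an outgoing ray is thus the measure $\dr N\coloneqq8\pi^2fL^2\,\dr L\,\dr y\,\dr s$. For a function $\varphi(U,s,y,L)$, we have $\int_0^s\varphi\,\dr N=\int_0^s\av{\varphi y}\,\dr s$ and
\begin{equation}\label{transport}
\partial_U\int_0^s\varphi\,\dr N=\int_0^s\av{\dot\varphi}\,\dr s-\big[\av{\varphi\dot s}\big]_0^s .
\end{equation}

\subsection{The exterior domain}
The equations above are regular at $w=0$. Null infinity is therefore a regular boundary, located at a finite value $s=S(U)$. We call $(w,a,b,Q,\varpi,G,G_s)$ the \emph{fields}.

\begin{proposition}\label{local}
For every datum, there are a maximal relatively open interval $I\subset[U_0,U_1]$ containing $U_0$, a smooth function $S>0$ on $I$, and a unique smooth solution on
$$\D\coloneqq\{U\in I,\ 0\leq s\leq S(U)\}$$
such that $w>0$ for $s<S$, $w=0$ on $\Ip=\{s=S\}$, and $f$ has compact support in $y>0$, locally uniformly in $U$. Moreover:
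\begin{enumerate}[label=(\alph*)]
\item If $\bar U\in I$, the same holds for nearby data. The solution on $\{U\leq\bar U\}$ depends continuously on the datum, and smoothly on parameters.
\item Let $\bar s>0$. Suppose that on $\D\cap\{s\leq\bar s\}$ the fields are bounded, and that on the support of $f$ we have $\dot s>0$ and bounds for $y$ and $y^{-1}$. Then all derivatives of the solution are bounded on this set, in terms of these bounds and the datum. If also $S\leq\bar s$ on $I$, then $I=[U_0,U_1]$.
\end{enumerate}
\end{proposition}

The proof is in Appendix \ref{App}. We set $U_h=\infty$ if $I=[U_0,U_1]$, and $U_h=\sup I$ otherwise.

\begin{definition}
The \emph{redshift function} is $A(U)\coloneqq a(U,S(U))$, for $U\in I$.
\end{definition}

Since $w_{ss}=w^3\av{Ly^2}$, the function $w(U,\cdot)$ cannot have a double zero. Hence $a\geq A>0$ on $\D$. With $\dr u=\dr U/A$, the metric takes the Bondi form
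\begin{equation}\label{bondi}
g=-\frac{A^2}{a^2}\Big(1-\frac{2\varpi}r+\frac{Q^2}{r^2}\Big)\dr u^2-2\frac Aa\,\dr u\,\dr r+r^2g_{\mathbb S^2}.
\end{equation}

\section{Boundedness and a first decay estimate}\label{Sec3}

From now on the datum is admissible. We write
$$\rho\coloneqq1+s,\qquad\qquad\eps\coloneqq\|f_0\|_\infty,$$
and $\eps$ is \emph{not} assumed to be small. The constants depend on $\ee$, $U_0$ and $\K$, on upper bounds for $\eps$ and for the fields on $\{s=0\}$, and on positive lower bounds for $\sigma_0^2-\cc$ and $a(U_0,0)$. In particular, they are locally uniform in the datum. An \emph{orbit from $\K$} is a solution of \eqref{flow} which starts at $s=0$, at time $\tau=0$, with $(U,y,L)\in\K$.

\subsection{Monotonicity}

\begin{lemma}\label{mono}
On $\D$ we have $b\geq0$, $0\leq w\leq w_1$, $Q_1\leq Q\leq Q_0$ and $\varpi_1\leq\varpi\leq M$. In particular, $\sigma\geq\sigma_0>1$ for $L\leq L_1$.
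\end{lemma}

\begin{proof}
On $\Ip$ we have $F=0$, hence $b=0$. So $\Ip$ is an ingoing ray, as is $\{s=0\}$. Every point of $\D\setminus\Ip$ is then joined by an ingoing ray to $\{U=U_0\}$, where $b=F/(2a)>0$. The equation for $e_-b$ keeps $b$ positive, and thus $w\leq w(U,0)\leq w_1$.

The charge is nondecreasing along $e_+$ and nonincreasing along $e_-$, which gives its bounds. It follows that $E>0$, so the same argument applies to $\varpi$. Finally, $\sigma_0^2>\cc\geq1$.
\end{proof}

\subsection{Jacobi fields}
Consider a variation $\delta$ of the fields at fixed $(U,s)$, and a variation $(\delta s,\delta y)$ of an orbit at fixed $(U,L)$. Set $J\coloneqq y\,\delta s$ and $X\coloneqq\delta y/y$. Linearising \eqref{flow} gives
\begin{equation}\label{lin}
\dot J=-\sigma J-X-\tfrac12y^2\delta G,\qquad\qquad\dot X=\Big(\tfrac12G_{ss}-\frac{\sigma_s}y\Big)J+\sigma X+\tfrac12y\,\delta G_s-\delta\sigma .
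\end{equation}
If the fields are not varied, this reduces to
\begin{equation}\label{jac}
\ddot J=qJ,\qquad\qquad q\coloneqq\sigma^2-\tfrac12G_{ss}+v^\perp(\sigma).
\end{equation}
Note that $v^\perp(\sigma)=\frac1{2y}\sigma_s-y\,e_-\sigma\geq0$.

Fix $L\in[L_0,L_1]$ and a point of $\D$ with $s>0$. Follow backwards the orbit through this point with rapidity $\chi$. It stays in $\D$ until it meets $\{s=0\}$ or $\{U=U_0\}$, because $\dot w<0$ on $\Ip$. Suppose that it meets $\{s=0\}$ after a time $\tau$, at $(U_{\rm in},y_{\rm in})$ with $U_{\rm in}>U_0$. Let $t$ be the backward proper time, and let $\J$ solve
$$\partial_t^2\J=q\J,\qquad\J(0)=0,\qquad\partial_t\J(0)=1 .$$
This is the Jacobi field with $\delta s=0$ and $X=1$ at our point. On $\{s=0\}$ we have $\dr U/\dr s=2y^2$ and $\dr y/\dr U=-\sigma$. Together with $X=\partial_t\J-\sigma\J$, this yields
\begin{equation}\label{foot}
\frac{\dr U_{\rm in}}{\dr\chi}=-2y_{\rm in}\J(\tau),\qquad\qquad\frac{\dr\log y_{\rm in}}{\dr\chi}=\big(\partial_t\J+\sigma\J\big)(\tau).
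\end{equation}

\begin{proposition}\label{noconj}
On $\D$ we have $-C\leq\frac12G_{ss}\leq\cc$. At each point, the maps $\chi\mapsto U_{\rm in}$ and $\chi\mapsto y_{\rm in}$ are defined on an interval, they are strictly monotone, and
\begin{equation}\label{expand}
\frac{\dr\log y_{\rm in}}{\dr\chi}\geq\cosh(\nu_0\tau),\qquad\qquad\nu_0\coloneqq(\sigma_0^2-\cc)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
The lower bound on $G_{ss}$ follows from Lemma \ref{mono}. The upper bound holds near $U_0$, where $f=0$. Suppose that $\frac12G_{ss}<\sigma_0^2$ for $U\leq\bar U$. Then $q>0$ there, so $\J(\tau)>0$ and $\partial_t\J\geq1$.

The set of $\chi$ for which $U_{\rm in}$ is defined is open. On each of its components, $U_{\rm in}$ increases as $\chi$ decreases, and so it stays away from $U_0$. By continuous dependence, a component cannot have a finite left endpoint. The set is therefore an interval.

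On this interval $\dr\log y_{\rm in}/\dr\chi\geq1$, and outside it $f=0$. Since $f=f_0(U_{\rm in},y_{\rm in},L)$, a change of variables gives $\av L\leq P_0$. By Lemma \ref{mono},
$$\tfrac12G_{ss}=1-6\varpi w+6Q^2w^2+3w^2\av L\leq\cc<\sigma_0^2 .$$
By continuity in $\bar U$, this holds on all of $\D$. Then $q\geq\nu_0^2$, which gives \eqref{expand}.
\end{proof}

\subsection{The support of the distribution function}

\begin{lemma}\label{support}
Let $\xi\coloneqq sy$. Along the orbits from $\K$,
$$\xi\leq\sigma_0^{-1},\qquad-C\leq\frac{\dot y}y\leq-\Big(\sigma_0-\frac\cc{\sigma_0}\Big),\qquad y\sim\rho^{-1},\qquad\dot\rho\sim\rho,\qquad-\frac{\dr\rho^{-1}}{\dr U}\sim1 .$$
\end{lemma}

\begin{proof}
By \eqref{flow},
\begin{equation}\label{xi}
\dot\xi=\tfrac12-\sigma\xi+\tfrac12(sG_s-G)y^2 .
\end{equation}
Proposition \ref{noconj} gives $G\leq\cc s^2$, $G_s\leq2\cc s$ and $sG_s-G\leq\cc s^2$. It also gives the corresponding lower bounds with $-C$ in place of $\cc$. At $\xi=\sigma_0^{-1}$ we get $\dot\xi\leq\frac12(\cc\sigma_0^{-2}-1)<0$. As $\xi=0$ initially, the first bound follows. The second is then read off from \eqref{flow}.

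In particular $\rho y=y+\xi\lesssim1$. Since $\frac{\dr}{\dr\tau}(\rho y)\geq\frac12-C\rho y$, we also have $\rho y\gtrsim1$. Finally $-C\leq Gy^2\leq\cc\sigma_0^{-2}<1$, so $\dot\rho\sim y^{-1}\sim\rho$. The last estimate follows from $\dot U=y$.
\end{proof}

\begin{corollary}\label{first}
There is $\theta\in(0,\frac12)$ such that, on $\D$,
\begin{gather}
n\lesssim\eps\rho^{-\theta},\qquad\int_s^S\dr N\lesssim\eps\rho^{-\theta},\qquad0\leq a-A\lesssim\eps w\rho^{-1-\theta},\label{first1}\\
w+As\gtrsim1,\qquad A(1+S)\sim1,\qquad a\rho+\rho^{-1}b\lesssim1 .\label{first2}
\end{gather}
Moreover, $E\lesssim1$ along the orbits from $\K$.
\end{corollary}

\begin{proof}
On the support of $f$ we have $\tau\sim\log\rho$ and $y_{\rm in}\in[y_0,y_1]$. By \eqref{expand}, the $\chi$-measure of the support at a point is $O(\rho^{-\theta})$ for some $\theta>0$. This bounds $n$. The rest of \eqref{first1} follows from $y\sim\rho^{-1}$, from \eqref{Ep}, and from the fact that $w$ decreases with $s$.

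For $\tilde s\leq s$, we then have
$$w(U,\tilde s)\leq w(U,s)+As+C\int_{\tilde s}^sw\rho^{-1-\theta}\,\dr s .$$
Gronwall's lemma gives $U_0\leq w(U,0)\lesssim w(U,s)+As$. Taking $s=S$ shows that $AS\gtrsim1$, while $AS\leq\int_0^Sa\,\dr s=w(U,0)$. The remaining bounds follow, using $b_s=O(1)$.
\end{proof}

\section{The redshift function and sharp decay}\label{Sec4}

\subsection{Two identities}
We introduce the weight
$$\psi\coloneqq\frac Ly\,\frac{\dr}{\dr\tau}(w^3y)=Lw^3\big(\tfrac12G_sy-\sigma\big)+3Lw^2\Big(yb-\frac a{2y}\Big).$$
It is bounded along the orbits from $\K$, and it vanishes on $\Ip$.

\begin{lemma}\label{ident}
There holds
\begin{gather}
A=a(U,0)-\int_0^SLw^3y\,\dr N,\qquad\qquad A'=\tfrac12F_w(U,0)-\int_0^S\psi\,\dr N,\label{A}\\
aG_s+F_w=2A'+2\int_s^S\psi\,\dr N .\label{Kid}
\end{gather}
In particular, $|A'|\lesssim1$.
\end{lemma}

\begin{proof}
The first identity is the integral of the equation for $a_s$. We differentiate it using \eqref{transport}. There is no contribution from $\Ip$. The boundary term at $s=0$ cancels the term $\frac12w^3\av L$ in $\partial_Ua(U,0)$. This gives the second identity. For the last one, \eqref{Ep} yields
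$$\partial_s(aG_s+F_w)=-w^3G_s\av{Ly^2}+6aw^2\av L-6w^2\av{Ey}+8\ee Qw^3\av y=-2\av{\psi y}.\qedhere$$
\end{proof}

\subsection{The distance to the near-horizon model}

\begin{definition}
We set $\E(U,s)\coloneqq|A'(U)|+A(U)\rho+\rho^{-\theta}$.
\end{definition}

Note that $\E\lesssim1$ and $\int_0^s\E\,\dr s\lesssim\rho\E$.

\begin{lemma}\label{error}
On $\D$, we have
$$n+a\rho+|F_w|+|G_{ss}-2|\lesssim\E,\qquad b+|G_s-2s|\lesssim\rho\E,\qquad|G-s^2|+|\partial_UG_s|\lesssim\rho^2\E .$$
Along the orbits from $\K$, we have $|\dot w|+|\ddot w|+|\dot\sigma|+v^\perp(\sigma)\lesssim\E$ and
\begin{equation}\label{psidot}
\dot\xi=\mathfrak p+O(\E),\qquad\dot\psi=Lw^3\mathfrak p+O(\E),\qquad\text{where}\quad\mathfrak p\coloneqq\tfrac12(1+\xi^2)-\sigma\xi .
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $n$ and $a\rho$ are in Corollary \ref{first}. They imply $F=2ab\lesssim\E$ and, by \eqref{Kid}, $|F_w|\lesssim\E$. We now use the algebraic identity
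$$w^2\big(\tfrac12F_{ww}-1\big)=3wF_w-6F .$$
It gives $|F_{ww}-2|\lesssim\E$ where $w$ is bounded below. Where $w$ is small, \eqref{first2} shows that $\E\gtrsim1$, so the same bound holds. Integrating \eqref{Ep} gives the estimates for $b$, $G_s$ and $G$.

Since $\partial_U=e_-+\frac G2\partial_s$, we obtain
\begin{equation}\label{dU}
|\partial_Uw|\lesssim\rho\E,\qquad\qquad|\partial_UQ|+|\partial_U\varpi|\lesssim\rho n .
\end{equation}
We differentiate $G_s=\int_0^sF_{ww}\,\dr s+6\int_0^sLw^2y^{-1}\dr N$ with respect to $U$. The first term is handled by \eqref{dU}. For the second one we apply \eqref{transport} to $\varphi=Lw^2y^{-1}$, for which $|\varphi|+|\dot\varphi|\lesssim\rho$. Both contributions are $O(\rho^2\E)$.

On the support of $f$, all the values of $y$ at a given point are comparable. Hence $|\dot\sigma|+v^\perp(\sigma)\lesssim n$, and
$$\dot w=yb-\frac a{2y}=O(\E),\qquad\ddot w=\nabla^2w(v,v)+\sigma v^\perp(w)=-\tfrac12F_w+O(n)-\sigma\Big(yb+\frac a{2y}\Big)=O(\E).$$
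The formula for $\dot\xi$ follows from \eqref{xi}. Finally,
$$\frac{\dr}{\dr\tau}(G_sy)=G_{ss}\dot sy+y^2\partial_UG_s+G_s\dot y=(1-\xi^2)+2\xi(\xi-\sigma)+O(\E)=2\mathfrak p+O(\E),$$
which gives the formula for $\dot\psi$.
\end{proof}

\begin{lemma}\label{holder}
The function $A'$ is H\"older continuous of exponent $\theta$, uniformly on $I$.
\end{lemma}

\begin{proof}
The term $F_w(U,0)$ in \eqref{A} is Lipschitz. We view $\int\psi\,\dr N$ as an integral over the particles, and we set $\psi=0$ once a particle has reached $\Ip$. Consider an interval $[U,U+d]$ with $d$ small.
\begin{itemize}
\item The particles which enter through $\{s=0\}$ during this interval have measure $O(\eps d)$.
\item Those with $\rho\geq c/d$ at time $U$ have measure $O(\eps d^\theta)$.
\item For the others, $\rho$ at most doubles if $c$ is small, by Lemma \ref{support}. Since $|\dot\psi|\lesssim1$ and $\dot U\sim\rho^{-1}$, the weight $\psi$ changes by $O(d\rho)$. They contribute at most $C\eps d\int_1^{1/d}\rho^{-\theta}\dr\rho\lesssim\eps d^\theta$.
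\end{itemize}
As $\psi$ is bounded, the result follows.
\end{proof}

\subsection{Sharp decay}

\begin{proposition}\label{sharp}
After decreasing $\theta$, the following holds. Consider an orbit from $\K$ through a point $(U,s)$, and let $\gamma\coloneqq C|A'(U)|$ with $C$ large enough.
\begin{enumerate}[label=(\alph*)]
\item At this point, $|\dot\xi|+|\dot\psi|\lesssim\E$.
\item Between $(U,s)$ and an earlier point $(\tilde U,\tilde s)$ of the orbit, the propagator of the homogeneous system \eqref{lin} has norm $O\big((\rho/\tilde\rho)^{1+\gamma}\big)$, in both time directions.
\item We have $\dr\log y_{\rm in}/\dr\chi\gtrsim\rho^{1-\gamma}$. Consequently, $n(U,s)\lesssim\eps\rho^{-1+\gamma}$.
\end{enumerate}
The last bound also holds, with $\|f_1\|_\infty$ in place of $\eps$, for any function transported from data $f_1$ supported in $\K$.
\end{proposition}

\begin{proof}
By Lemma \ref{support}, $U-\tilde U\lesssim\tilde\rho^{-1}$. Lemma \ref{holder} then gives $\E(\tilde U,\tilde s)\lesssim\E(U,\tilde s)$. Since $\dr\tau\sim\dr\rho/\rho$ and $A(U)\rho\lesssim1$, we deduce
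\begin{equation}\label{intE}
\int_{\tilde\tau}^\tau\E\,\dr\tau\lesssim1+|A'(U)|\log\frac\rho{\tilde\rho}.
\end{equation}

Let $\nu=(\sigma^2-1)^{1/2}\gtrsim1$ and $\xi_*=\sigma-\nu$. Then $\mathfrak p=\frac12(\xi-\xi_*)(\xi-\sigma-\nu)$, and the last factor is at most $1-\sigma_0<0$. Moreover $|\dot\xi_*|+|\dot\nu|\lesssim\E$. By \eqref{psidot} and Duhamel's formula,
$$|\xi-\xi_*|\lesssim\rho^{-c}+\int_0^s\Big(\frac{\tilde\rho}\rho\Big)^c\E(U,\tilde s)\frac{\dr\tilde s}{\tilde\rho},$$
where $c>0$ does not depend on $\theta$. We take $\theta<c$, which preserves all the previous estimates. Then $|\xi-\xi_*|\lesssim\E$, and (a) follows from \eqref{psidot}.

We now have $\dot y/y=\xi-\sigma+O(\E)=-\nu+O(\E)$. As $y\sim\rho^{-1}$, this gives
\begin{equation}\label{intnu}
\int_{\tilde\tau}^\tau\nu\,\dr\tau=\log\frac\rho{\tilde\rho}+O\Big(1+|A'(U)|\log\frac\rho{\tilde\rho}\Big).
\end{equation}
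By Lemma \ref{error}, $q=\nu^2+O(\E)$. For a solution of \eqref{jac}, the quantities $Z_\pm=\dot J\pm\nu J$ thus satisfy
$$\dot Z_\pm=\pm\nu Z_\pm+O(\E)|J|,\qquad\qquad|Z_+|+|Z_-|\sim|J|+|X| .$$
Gronwall's lemma, \eqref{intE} and \eqref{intnu} prove (b).

For (c), set $Z=\partial_t\J+\nu\J$. Since $\J\geq0$ and $\partial_t\J>0$, we have $\J\lesssim Z$, so $\partial_t\log Z=\nu+O(\E)$. Hence $Z(\tau)\gtrsim\rho^{1-\gamma}$, and \eqref{foot} gives the first bound. The bounds on the densities follow by the change of variables $\chi\mapsto\log y_{\rm in}$, which is injective by Proposition \ref{noconj}.
\end{proof}

The loss $\gamma$ is harmless when $A$ does not cross zero transversally.

\begin{corollary}\label{critical}
Let $U\in I$ and $\eta>0$. Assume that $U+\eta\in I$, or that $U_h<\infty$ and $A'\to0$ at $U_h$. Then, with constants depending also on $\eta$ in the first case,
$$|A'(U)|\lesssim A(U)^{\frac\theta{1+\theta}},\qquad\quad n(U,s)\lesssim\eps\rho^{-1},\qquad\quad\big|A''(U)-\tfrac12(bF_{ww})(U,0)\big|\lesssim\eps .$$
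\end{corollary}

\begin{proof}
If $U_h<\infty$, then $A\to0$ at $U_h$. Indeed $A$ is Lipschitz, and a positive limit would bound $S$, contradicting Proposition \ref{local}(b). In the second case we may thus extend $A$ by zero as a $C^{1,\theta}$ function.

Near $U_0$, $A$ is bounded below and the first estimate is trivial. Elsewhere, we use
$$0\leq A(U+d)\leq A(U)+dA'(U)+C|d|^{1+\theta}$$
with $d=-c\,\mathrm{sgn}(A')|A'|^{1/\theta}$ and $c$ small. This proves the first estimate. Since $1+S\sim A^{-1}$, it implies $|A'|\log(1+S)\lesssim1$. So $\rho^\gamma\lesssim1$ on the whole ray, and $n\lesssim\eps\rho^{-1}$.

Finally, we differentiate \eqref{A} once more, using \eqref{transport}:
$$A''=\tfrac12(bF_{ww})(U,0)+O(\eps)-\int_0^S\av{\dot\psi}\,\dr s .$$
By Proposition \ref{sharp}(a), the integral is bounded by
$$C\eps\int_0^S\E\,\frac{\dr s}\rho\lesssim\eps\big(|A'|\log(1+S)+AS+1\big)\lesssim\eps .\qedhere$$
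\end{proof}

\section{The final state}\label{Sec5}

We prove Theorem \ref{T1}. If $U_h=\infty$ we are in case (a), and this is an open condition by Proposition \ref{local}(a). Assume now that $U_h<\infty$. We saw in the last proof that $A\to0$ at $U_h$, so that $S\to\infty$. By Lemma \ref{holder}, the limit
$$\kappa\coloneqq-\lim_{U\uparrow U_h}A'(U)\geq0$$
exists. Since $A\lesssim U_h-U$, the Bondi time tends to infinity.

\subsection{The event horizon}
By Proposition \ref{local}(b), the solution extends smoothly to $\Hp=\{U=U_h,\ 0\leq s<\infty\}$. If $U_h<U_1$, it extends to a neighbourhood of $\Hp$ by the local existence argument of Appendix \ref{App}. The estimates of Sections \ref{Sec3} and \ref{Sec4} pass to $\Hp$, with $A=0$ and $A'=-\kappa$.

On $\Hp$, the derivatives $Q_s$, $\varpi_s$ and $w_s$ are $O(\eps\rho^{-1-\theta})$. Hence $(Q,\varpi,w)$ has a limit $(Q_\infty,M_\infty,w_\infty)$, and $w\geq w_\infty\gtrsim1$ by \eqref{first2}. The $g$-affine parameter $\int w^{-2}\dr s$ is comparable to $s$, so $\Hp$ is complete. Moreover $F=2ab\to0$, and $F_w\to-2\kappa$ by \eqref{Kid}. This says that $1/w_\infty$ is a root of
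$$1-\frac{2M_\infty}r+\frac{Q_\infty^2}{r^2},$$
and that the derivative of this function at that root is $2\kappa\geq0$. Therefore $M_\infty\geq Q_\infty>0$, $1/w_\infty=r_+$, and $\kappa$ is the final surface gravity. In particular, \emph{the black hole is extremal if and only if $\kappa=0$.}

Let $s(U,V)$ be the ingoing ray with $s(U_0,V)=V<S(U_0)$. We have $e_-\log\partial_Vs=-\frac12G_s\leq e_-\log b$, and so
\begin{equation}\label{rays}
\partial_Vs\leq\frac b{b(U_0,V)}\lesssim\frac\rho{b(U_0,V)} .
\end{equation}
Thus $s$ stays bounded along each of these rays, and they all reach $\Hp$. Since $r$ decreases along them, $r\leq r_+$ on the part $\{U\geq U_h\}$ of the development. So $\Hp$ is the event horizon.

\subsection{Convergence}
Given $(U,s)\in\D$, let $\tilde s=\min\big(s,c/(U_h-U)\big)$, with $c$ so small that $\tilde s\leq S$ on $[U,U_h)$. We join $(U,s)$ to $(U,\tilde s)$, then to $(U_h,\tilde s)$, and then to $(U_h,\infty)$. By \eqref{first1} and \eqref{dU}, the variation of $Q$ and $\varpi$ along this path is at most
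$$C\eps\big(\tilde\rho^{-\theta}+(U_h-U)\tilde\rho^{1-\theta}\big).$$
This proves \eqref{conv}. If $\kappa=0$, Corollary \ref{critical} allows us to take $\theta=1$.

For $s\geq\tilde s$, we have $w(U,s)\geq w(U,\tilde s)-As-C\tilde\rho^{-\theta}$. Fix $\tilde s$ large and let $U\to U_h$. We find that $r\geq r_++\eta$ forces $As\geq c(\eta)>0$ for $U$ near $U_h$. By \eqref{first1}, $a/A-1=O(A^\theta)$ in this region. The convergence of the metric follows from \eqref{bondi} and \eqref{conv}.

\subsection{The boundary of the noncollapsing set}
Suppose that $U_h<U_1$ and that the datum is a limit of noncollapsing data. For these data, Corollary \ref{critical} with $\eta=U_1-U_h$ gives $|A'|\lesssim A^{\theta/(1+\theta)}$ on $[U_0,U_h)$, with a uniform constant. By Proposition \ref{local}(a), the limit solution satisfies the same inequality. Letting $U\uparrow U_h$ gives $\kappa=0$. This completes the proof of Theorem \ref{T1}.\qed

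\section{The threshold near extremal Reissner--Nordstr\"om}\label{Sec6}

We work under the assumptions of Theorem \ref{T2}, with $\eps_0\ll\eta_0\ll1$. For the datum $(1,1,0)$, condition \eqref{H} is the assumption on $L_1$. All our data are therefore admissible, with uniform constants. Lemma \ref{mono} gives $|\varpi-M|+|Q-Q_0|\lesssim\eps$. By \eqref{A},
\begin{equation}\label{close}
\big\|A-\tfrac12U^2\big(1-2MU+Q_0^2U^2\big)\big\|_{C^1(I)}\lesssim\eps .
\end{equation}
So $A'$ is small near $U=1$, and away from $U=1$ the function $S$ is bounded. We may thus use Proposition \ref{sharp} with $\gamma=\frac18$ on all of $\D$.

\subsection{Variation of the data}

\begin{proposition}\label{vary}
Consider a smooth family of data. Let $\delta$ be the derivative with respect to the parameter, and let $D\coloneqq|\delta M|+|\delta Q_0|+\|\delta f_0\|_\infty$. For $U\in I$, we have
$$\delta A=-U^3\delta M+Q_0U^4\delta Q_0+O\big(\eps D+\|\delta f_0\|_\infty\big),\qquad\qquad|\delta A'|\lesssim DA^{-1/4}.$$
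\end{proposition}

\begin{proof}
On $\{s=0\}$, the equations \eqref{Em} show that the variations of the fields are $O(D)$. They also show that $\delta a(U,0)$ has the form claimed for $\delta A$. Fix $\bar U\in I$ and set
$$\Theta\coloneqq D+\sup_{\D\cap\{U\leq\bar U\}}\Big(|\delta a|+\rho^{-1}\big(|\delta w|+|\delta Q|+|\delta\varpi|\big)+\rho^{-2}\big(|\delta b|+|\delta G_s|\big)\Big).$$
This is finite by Proposition \ref{local}(a).

\emph{The orbits.} We vary each orbit from $\K$ while keeping its initial point fixed. Since $|\delta G|\lesssim\Theta\rho^3$, the source terms in \eqref{lin} are $O(\Theta\rho)$. By Proposition \ref{sharp}(b),
$$|J|+|X|\lesssim\Theta\int_0^s\Big(\frac\rho{\tilde\rho}\Big)^{9/8}\dr\tilde s\lesssim\Theta\rho^{9/8}.$$

\emph{The fluxes.} We say that $\varphi$ has \emph{order $k$} if, along the orbits from $\K$,
$$|\varphi|+\rho|\partial_s\varphi|+y|\partial_y\varphi|\lesssim\rho^k,\qquad\qquad|\delta\varphi|\lesssim\Theta\rho^{k+1}.$$
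By Corollary \ref{first} and \eqref{Ep}, the function $Lw^3y$ has order $-1$. The functions $1$, $E$ and $\psi$ have order $0$. The functions $Lw^2y^{-1}$ and $Lw^3y^{-1}$ have order $1$.

Let $\dr\widetilde N$ be the measure obtained by transporting $\delta f_0$. Since $\dr N$ is the image of the initial measure under the flow,
$$\delta\int_0^s\varphi\,\dr N=\int_0^s\big(\delta\varphi+y^{-1}J\,\partial_s\varphi+yX\,\partial_y\varphi\big)\,\dr N-\av{\varphi J}(U,s)+\int_0^s\varphi\,\dr\widetilde N .$$
The first integrand is $O(\Theta\rho^{k+9/8})$. By Proposition \ref{sharp}(c), $n\lesssim\eps\rho^{-7/8}$, and $\dr N$ has density $O(\eps\rho^{-15/8})$ in $s$. The same holds for $\dr\widetilde N$, with $\|\delta f_0\|_\infty$ in place of $\eps$. Hence, for $k\in\{-1,0,1\}$,
\begin{equation}\label{fluxvar}
\Big|\delta\int_0^s\varphi\,\dr N\Big|\lesssim\big(\eps\Theta+\|\delta f_0\|_\infty\big)\,\rho^{\max(0,\,k+1/4)}.
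\end{equation}

\emph{The fields.} We integrate \eqref{Ep} from $s=0$ and apply \eqref{fluxvar}. This gives successively
$$|\delta a|\lesssim D+\eps\Theta,\qquad|\delta w|+|\delta Q|+|\delta\varpi|\lesssim(D+\eps\Theta)\rho,\qquad|\delta b|+|\delta G_s|\lesssim(D+\eps\Theta)\rho^2 .$$
Thus $\Theta\lesssim D+\eps\Theta$. For small $\eps_0$ we get $\Theta\lesssim D$, uniformly in $\bar U$.

It remains to vary the two identities in \eqref{A}. Their integrands vanish on $\Ip$, so the variation of $S$ does not contribute. We conclude by \eqref{fluxvar} with $k=-1$ and $k=0$, and $1+S\sim A^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

\emph{Step 1: Comparison.} If $\delta A\geq0$ on $I$ along a path of data, then $U_h$ is nondecreasing along this path. To see this, let $\bar U\in I$ at some parameter. As long as $\bar U$ remains in $I$, the positive lower bound for $A$ on $[U_0,\bar U]$ persists. By Proposition \ref{local}(a), the bound also holds on $I\cap[U_0,\bar U]$ at a limiting parameter. As $A\to0$ at a finite $U_h$, we still have $\bar U\in I$ there. Since the condition $\bar U\in I$ is also open, it holds along the rest of the path.

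In particular $U_h$ is nonincreasing in $M$, because $-\partial_MA\sim1$ by Proposition \ref{vary}.

\emph{Step 2: The critical mass.} By \eqref{close}, the datum is noncollapsing if $M<Q_0-C\eps$, and collapsing if $M>Q_0+C\eps$. Moreover, a finite $U_h$ satisfies $|U_h-1|\lesssim\eta_0^{1/2}$, so $U_h<U_1$. Let $M_*$ be the infimum of the collapsing masses. Then $|M_*-Q_0|\lesssim\eps$ and (a) holds. By Theorem \ref{T1}, the mass $M_*$ gives an extremal black hole. We denote its redshift function by $A_*$ and its horizon by $U_*$.

Fix a small $\eta_1>0$, with $\eta_0\ll\eta_1^2$. For $M\leq M_*$, Corollary \ref{critical} gives
\begin{equation}\label{convex}
\tfrac12\leq A''\leq2\qquad\text{on }I\cap[1-\eta_1,1+\eta_1].
\end{equation}
Hence $A_*\sim(U_*-U)^2$ and $u\sim(U_*-U)^{-1}$. The estimates in (b) follow from \eqref{conv} with $\theta=1$, from $n\lesssim\eps\rho^{-1}$, and from $\Ric(\partial_s,\partial_s)=2w^2\av{Ly^2}$.

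\emph{Step 3: Supercritical masses.} Let $M=M_*+\mu$ with $\mu>0$, and let $U<U_h(M)$. For $M'\in[M_*,M]$, Proposition \ref{vary} gives $A(U;M')-A(U;M)\sim M-M'$. Therefore
$$\big|A'(U;M)-A_*'(U)\big|\lesssim\int_{M_*}^M(M-M')^{-1/4}\,\dr M'\lesssim\mu^{3/4}.$$
Let $U\uparrow U_h(M)$. We obtain $A_*(U_h(M))\sim\mu$, so $-A_*'(U_h(M))\sim\mu^{1/2}$ by \eqref{convex}. As $\mu\lesssim\eta_0$ is small, we conclude that $\kappa\sim\mu^{1/2}$. This proves (c).

\emph{Step 4: The interior of the critical solution.} Let $M\uparrow M_*$. Then $A(U_*;M)\lesssim M_*-M$ tends to zero, and $A'(U_*;M)\to0$ by Corollary \ref{critical}. By \eqref{convex} and \eqref{close},
$$\liminf_{M\uparrow M_*}A(U;M)\gtrsim(U-U_*)^2\qquad\text{on }[U_0,U_1].$$
By Proposition \ref{local}(b), a subsequence converges smoothly on bounded ranges of $s$. The limit is a smooth solution with mass $M_*$, defined for all $U\leq U_1$. It satisfies $a\geq0$, and $a>0$ for $U\neq U_*$. Along every outgoing ray with $U\neq U_*$, $w$ reaches zero.

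The bound \eqref{rays} holds for this limit, so each ingoing ray from the initial cone continues up to $U_1$. The limit thus contains the maximal development, which consequently has no trapped sphere. It contains it strictly, since $r\leq r_+$ on the part $\{U>U_*\}$ of the development. This completes the proof of (b).

\emph{Step 5: Lipschitz regularity.} Vary $(Q_0,f_0)$ along a short segment, and choose
$$\delta M=-\big(U_1+\tfrac18\big)|\delta Q_0|-C\|\delta f_0\|_\infty$$
with $C$ large. Then $\delta A\geq0$ by Proposition \ref{vary}, so noncollapse is preserved by Step 1. We start from masses just below $M_*$, and then exchange the roles of the endpoints. By convexity of the domain of $M_*$, we obtain
\begin{equation}\label{lip}
\big|M_*(Q_0,f_0)-M_*(\tilde Q_0,\tilde f_0)\big|\leq\big(U_1+\tfrac18\big)|Q_0-\tilde Q_0|+C\|f_0-\tilde f_0\|_\infty .
\end{equation}
This completes the proof of Theorem \ref{T2}.\qed

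\section{The horizon instability}\label{Sec7}

We prove Theorem \ref{T3}. On an extremal horizon, $\E=\rho^{-\theta}$ and Proposition \ref{sharp} holds with $\gamma=0$. The conformal factor does not affect the relation $\nabla_{e_+}e_-=0$, so $e_-$ is parallel for $g$ along $\Hp$. The electromagnetic field does not contribute to $\Ric(e_-,e_-)$. Hence
\begin{equation}\label{ricci}
\Ric(e_-,e_-)=\tfrac12w^2\av{Ly^{-2}}\sim\rho^2n\lesssim\eps\rho\qquad\text{on }\Hp .
\end{equation}

\subsection{The lower bound}
Reaching $\Ip$ and reaching $\Hp$ are disjoint open conditions on an orbit. The assumption on the segment therefore holds for all $(U,L)$ in a small compact rectangle $\mathcal N$, with $f_0\geq c>0$ on $\mathcal N\times[y_a,y_b]$.

Fix $(U,L)\in\mathcal N$. Consider the maximal subinterval containing $y_b$ on which the orbits reach $\Hp$, and let $s_{\mathcal H}(y)$ be the point of arrival. This function is continuous. It tends to infinity at the other end of the subinterval, since otherwise the limiting orbit would also reach $\Hp$. It thus takes every value $s\geq s_0$, where $s_0$ is independent of $(U,L)\in\mathcal N$.

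Fix such an $s$. For every $(U,L)\in\mathcal N$, there is an orbit through $(U_h,s)$ with $U_{\rm in}=U$ and $f\geq c$. By \eqref{foot} and Proposition \ref{sharp}(b), $|\dr U_{\rm in}/\dr\chi|\lesssim\rho$ along these orbits. For each $L$, their rapidities therefore have measure at least $c'\rho^{-1}$. We conclude that $n\geq c''\rho^{-1}$, and \eqref{ricci} gives the lower bound for $\Ric(e_-,e_-)$.

Since $Y=w^2b^{-1}e_-$, the bound for $\Ric(Y,Y)$ follows from the next lemma.

\begin{lemma}
On an extremal horizon, $|b(U_h,s)-b(U_h,0)|\lesssim\eps$.
\end{lemma}

\begin{proof}
On $\Hp$ we have $a=\int_s^\infty Lw^3y\,\dr N$ and, by \eqref{Kid}, $F_w=-aG_s+2\int_s^\infty\psi\,\dr N$. We insert these in the equation for $b_s$, integrate up to $\bar s$, and use Fubini's theorem:
$$b(\bar s)-b(0)=-\int_0^{\bar s}\big(Lw^3\dot s+s\psi\big)\,\dr N+\int_{\bar s}^\infty\big(\tfrac12Lw^3y\,G(\bar s)-\bar s\psi\big)\,\dr N .$$
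The measure $\dr N$ has density $O(\eps\rho^{-2})$, so the second integral is $O(\eps)$. The first integrand equals $Lw^3y^{-1}\dot\xi+3Lw^2s\dot w$. It is $O(\rho^{1-\theta})$ by Lemma \ref{error} and Proposition \ref{sharp}(a), so the first integral is $O(\eps)$ too.
\end{proof}

\subsection{The explicit criterion}\label{criterion}
For the datum $(1,1,0)$, the energy $E$ is conserved, and
$$L^2\dot w^2=(E-\ee w)^2-L^2w^2(1-w)^2,\qquad\qquad\ddot w=-w(1-w)(1-2w)-\sigma\Big(\frac EL-\sigma w\Big).$$
The initial points with $E=\ee$ and $\dot w>0$ form the surface \eqref{yc}. Near it, $E$ increases with $y$.
\begin{itemize}
\item If $y$ is slightly larger than $y_c$, then $E-\ee w-Lw(1-w)\geq E-\ee>0$ for $w\leq1$. So $\dot w$ is bounded below, and the orbit reaches $\Hp$.
\item If $y$ is slightly smaller than $y_c$, then $w\leq E/\ee<1$. Since $E/L-\sigma w\geq w(1-w)$ and $\sigma>1$, $\ddot w$ is bounded above by a negative constant. The orbit reaches $\Ip$.
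\end{itemize}
Take a short segment across \eqref{yc} on which $f_1>0$, and consider threshold data converging to $(1,1,0)$. By \eqref{close}, $U_h\to1$. The escaping endpoint still escapes, by Proposition \ref{local}(a). For the other endpoint, $s$ is bounded at $U=1-\eta$, uniformly in small $\eta>0$, once the data are close enough to the limit. By Lemma \ref{support}, $\rho^{-1}$ changes by $O(\eta)$ in the remaining time. So this orbit still reaches $\Hp$. This completes the proof of Theorem \ref{T3}.\qed

\section{Data with a regular centre}\label{Sec8}

We prove Theorem \ref{T4}. As in \cite{KU}, we use a main beam which bounces by electric repulsion, and a weak inner beam which provides the charge repelling its innermost particles. The limiting dynamics is that of the bouncing charged null dust of Ori \cite{O}.

\subsection{The reference datum}
Let $U_0=\frac14$. For small $\ell>0$, let $\K_*=\K_{\rm main}\cup\K_{\rm in}$, where
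$$\K_{\rm main}=[\tfrac12,3]\times[1,2]\times[\ell,2\ell],\qquad\qquad\K_{\rm in}=[5,6]\times[1,2]\times[1,2].$$
On $\{s=0\}$, the equations for $w$ and $b$ involve only $f_0$. With $a=F/(2b)$, the equations for $Q$ and $\varpi$ form a triangular linear system, which we solve starting from $Q=\varpi=0$ at $U=6$. This defines $(M,Q_0)$ as smooth functions of $f_0$ for the sup norm, as long as $w$ stays finite.

Choose a smooth nonincreasing $\beta$ with $\beta=1$ for $U\leq\frac{15}8$, $\beta=0$ for $U\geq\frac{17}8$, and $\int_0^\infty\beta^2\dr U=2$. Choose $f_{\rm main}\geq0$, supported in $\K_{\rm main}$, as the product of $-\beta'(U)$ and fixed bump functions of $y$ and $L/\ell$. Normalise it so that $\frac12\ee\av{y^{-1}}=-\beta'$. Then $\av L$ and $P_0$ are $O(\ell)$ for this beam. Fix a nonzero $f_{\rm in}\geq0$ supported in $\K_{\rm in}$, and consider
$$f_0=\lambda\big(f_{\rm main}+\eta f_{\rm in}\big).$$
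As $\eta,\ell\to0$, the solution of \eqref{Em} converges, together with its $\lambda$-derivative, to
$$w=U,\qquad Q=\lambda\beta,\qquad2a=U^2\Big(1-\lambda^2U\int_U^\infty\beta^2\Big),\qquad M=\lambda^2,\qquad Q_0=\lambda .$$
For $\lambda=1$, the last bracket equals $(1-U)^2$ when $U\leq\frac{15}8$, and it is at least $\frac{15}{32}$ when $U\geq\frac{15}8$.

We choose $\eta$ small, and then $\ell\ll\eta$. There is then $\lambda$ close to $1$ for which $M=Q_0\eqqcolon m$, and $m$ is close to $1$. We let $f_*$ be the corresponding datum. In what follows, $\mathcal U$ and $\lambda_0$ are chosen small after $\eta$ and $\ell$, and $f_0=\lambda\tilde f$. We have $a(U,0)\geq c_0$ on $[\frac54,4]$, with $c_0>0$ independent of $\eta$ and $\ell$.

\subsection{The outer region}
The datum $f_*$ vanishes for $U\leq\frac54$. Theorem \ref{T2}, rescaled to the reference mass $m$, thus applies to the restriction $f_0^{\rm out}$ of $f_0$ to $[U_0,\frac54]$. Consider the function
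$$\Lambda(\lambda,\tilde f)\coloneqq M-M_*\big(Q_0,f_0^{\rm out}\big).$$
It is Lipschitz, and it vanishes at $(1,f_*)$. The derivatives $\partial_\lambda M$ and $\partial_\lambda Q_0$ are close to $2$ and $1$, while $\|\partial_\lambda f_0^{\rm out}\|_\infty$ is as small as we wish. By \eqref{lip} with $U_1=\frac54$, the function $\Lambda$ increases in $\lambda$ with slope at least $\frac12$. It therefore has a unique zero $\lambda_*(\tilde f)$, which is Lipschitz in $\tilde f$. This proves (b) and (c). If $\lambda<\lambda_*$, all the cones with $U\leq\frac54$ reach $\Ip$.

\subsection{Dispersion}
Let $\lambda<\lambda_*$. On $[U_0,4]$ we have $Q_1\gtrsim\eta$, $L_1=2\ell$ and $\cc=O(1)$. The datum is thus admissible on this interval, and $\sigma_0\gtrsim\eta/\ell$ is large. By Lemma \ref{support}, $y\leq2$ and $\dr y/\dr U\leq-\sigma_0/2$ along the orbits from $\K_{\rm main}$. The number of these particles is $O(1)$, so \eqref{A} gives
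$$A(U)\geq a(U,0)-C\ell\geq c_0/2\qquad\text{on }I\cap[\tfrac54,4].$$
Hence every cone with $U\leq4$ reaches $\Ip$. Since $y$ stays positive, all the particles of the main beam have reached $\Ip$ before $U=3+4/\sigma_0<4$.

The cone $\{U=4\}$ therefore contains no particles. For $U\geq4$, the solution is determined by the fields at $(4,0)$ and by the inner beam. These data are close to those of Minkowski space, where $G=s^2$ and $\sigma=0$. In Minkowski space, the orbits starting at $s=0$ satisfy
$$\ddot w=-w,\qquad\qquad y=y(0)\cos^{-2}(\tau/2).$$
They reach $w=0$ transversally at a time $\tau<\pi$, and hence at a finite $U$. By compactness, there is $U_2>7$ such that all those issued from $\K_{\rm in}$ do so before $U_2-1$.

By Proposition \ref{local}(a), for small $\eta$ and $\ell$ our solution exists up to $\Ip$ on $[4,U_2]$, and $f=0$ on $\{U=U_2\}$. As $Q=\varpi=0$ at $(U_2,0)$, it is flat from this cone onwards. This proves (a).

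\subsection{Untrapped data with curvature growth}
The surface \eqref{yc}, rescaled to the mass $m$, meets the interior of $\K_{\rm main}$ in the region $U<1/m$. Let $\tilde f=f_*+\mu f_1$, where $f_1\geq0$ is supported near such a point and is positive there. For small $\mu>0$, Section \ref{criterion} shows that Theorem \ref{T3} applies to the critical solution.

In particular, particles cross $\Hp$, so $a(U_h,0)=\int_0^\infty Lw^3y\,\dr N>0$. For the other values $U\leq\frac54$, we have $a(U,0)>0$ by Step 4 of the proof of Theorem \ref{T2}. For $U\geq\frac54$ this holds by construction. The strict inequality $a(U,0)>0$ persists for $\lambda$ near $\lambda_*$. This completes the proof of Theorem \ref{T4}.\qed

\appendix

\section{Local theory of the reduced system}\label{App}

We prove Proposition \ref{local}. The reduced system consists of \eqref{Ep} and the Vlasov equation
\begin{equation}\label{vlasov}
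\partial_Uf+\Big(\frac1{2y^2}-\frac G2\Big)\partial_sf+\Big(\frac{G_sy}2-\sigma\Big)\partial_yf=0,
\end{equation}
with boundary values at $s=0$ given by $f_0$ and by the solution of \eqref{Em}.

\subsection{Existence}
Near $U_0$, the solution is Reissner--Nordstr\"om. Suppose that it is known up to $\bar U$. We extend $f(\bar U,\cdot)$ smoothly beyond $S(\bar U)$, with support in $s\leq S(\bar U)+\eta$, and we work on $[0,S(\bar U)+2\eta]$ with $\eta$ small.

Given $f$, the equations \eqref{Ep} are polynomial ordinary differential equations in $s$. They determine fields which are as regular as $f$ and have one more $s$-derivative. Given the fields, \eqref{vlasov} is a linear transport equation. The boundary $s=0$ is strictly inflow, and for a short time the support does not reach the other end. The resulting iteration preserves a ball of $C^1$ and contracts in $C^0$ on a short interval of $U$.

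Derivatives of order $k$ in $(s,y,L)$ of the coefficients of \eqref{vlasov} involve at most $k-1$ derivatives of the moments of $f$. The derivatives of $f$ of each order therefore satisfy linear transport equations, whose coefficients are controlled by the lower orders. Their boundary values, as well as the $U$-derivatives, are computed from the equations. This gives smoothness. Applied to differences and to derivatives with respect to parameters, the same estimates give uniqueness and (a).

These estimates also give the bounds in (b), since the backward orbits remain in $\D\cap\{s\leq\bar s\}$. If $S\leq\bar s$, the solution extends smoothly to $\sup I$. The zero of $w$ is simple there, so the construction can be restarted. The same construction, on a fixed interval of $s$, extends the solution across the horizon.

\subsection{Propagation of the constraints}
Let $\omega$ be the one-form with $\omega(e_+)=-a$ and $\omega(e_-)=b$. Consider
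\begin{gather*}
C_1=\dr w-\omega,\qquad C_2=\dr Q-\ee\av{v^\perp},\qquad C_3=\dr\varpi-\av{Ev^\perp},\\
C_4=\nabla\omega-\tfrac12F_wh-w^3\av{Lv^\perp\otimes v^\perp},
\end{gather*}
where $C_4$ is viewed as a covector-valued one-form. These forms vanish on $e_+$ by \eqref{Ep}, and they vanish at $s=0$. The Vlasov equation gives $\operatorname{div}\av{\varphi v}=\av{\dot\varphi}$, and in particular
$$\operatorname{div}\av v=0,\qquad\qquad\operatorname{div}\av{Lv\otimes v}=\ee Q\av{v^\perp}.$$
We compute the exterior derivatives modulo terms linear in the $C_j$.
\begin{itemize}
\item $\dr C_1=0$ by the symmetry of the last two terms of $C_4$, and $\dr C_2=0$ because $\operatorname{div}\av v=0$.
\item $\dr C_3$ is a multiple of $\av{\dot E}$. This is the average over pairs of particles of
$$\ee^2w\,h(\tilde v^\perp,v)-w^3L\tilde L\,h(\tilde v^\perp,v)\,h(\tilde v^\perp,v^\perp).$$
This expression is odd under the exchange of the two particles, so the average vanishes.
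\item Using $v^\perp\otimes v^\perp=v\otimes v+h$, the covariant exterior derivative of $C_4$ reduces to a multiple of $\big(\mathrm R(h)+F_{ww}+6w^2\av L\big)\omega$, which is zero.
\end{itemize}
The components $C_j(e_-)$ thus solve a linear homogeneous system along the outgoing rays, and so they vanish. This proves \eqref{Em}. It follows that $F-2ab$ is constant, hence zero.

Finally, $b=0$ and $\dot w=-a/(2y)<0$ on $\{w=0\}$. No orbit enters $\D$ through this boundary, so the solution on $\D$ does not depend on the extension of $f$ chosen above.\qed

\end{document}
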